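# Wandering domains for analytic near-integrable symplectic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct exact symplectic maps of $\mathbb T^n\times\mathbb R^n$ that have a wandering domain and are arbitrarily close to the standard integrable twist map on a fixed complex strip. Such examples were previously known in non-analytic Gevrey classes.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\mathbb A^n=\mathbb T^n\times\mathbb R^n$. Let $\Phi(\theta,I)=(\theta+I,I)$ be the time-one map of $\frac12|I|^2$. A *wandering domain* is a nonempty connected open set whose iterates are pairwise disjoint. For $n=1$, KAM circles prevent exact symplectic perturbations of $\Phi$ from having one.

**Previous results.** Marco and Sauzin [MS2] constructed Gevrey-$\alpha$ perturbations with wandering domains, for $\alpha>1$ and $n\ge2$. Lazzarini, Marco and Sauzin [LMS] proved that wandering domains are exponentially small for every $\alpha\ge1$, including the analytic case $\alpha=1$. They also gave examples with exponential lower bounds. As they stress, those examples rely on bump functions and require $\alpha>1$.

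In the analytic class, there are drifting orbits with nearly optimal speed [LM, Z]. Recent work gives robustly transitive sets and ergodic laminations [P1, P2], and Lyapunov unstable equilibria and tori [FPSS]. Du [D] studies orbits with linear momentum drift for generic twist maps. To my knowledge, no analytic near-integrable twist map with a wandering domain was known.

**Theorem.** There is an absolute constant $\sigma>0$ with the following property. For every $n\ge2$ and $\varepsilon>0$ there is an exact symplectic diffeomorphism $\Psi$ of $\mathbb A^n$, commuting with the translations of $I$ by $2\pi\mathbb Z^n$, such that:

1. $\Psi$ extends holomorphically to $\{|\operatorname{Im}\theta|_\infty,|\operatorname{Im}I|_\infty<\sigma\}$, and $|\Psi-\Phi|<\varepsilon$ there.
2. Some positive iterate of $\Psi$ maps a nonempty bounded open set $B$ onto its translate by $I_1\mapsto I_1+4\pi$.

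In particular, $\Psi$ has a wandering domain.

For the last assertion, note that $\Psi^k(B)\cap B=\emptyset$ for large $|k|$. So no point of $B$ is periodic, and a small ball around any point of $B$ is wandering. Taking products with $\Phi$ reduces the theorem to $n=2$.

As in [LM], the width $\sigma$ is fixed but small. We give no lower bound on the size of $B$.

**Method.** We start from the synchronization idea of Herman, Marco and Sauzin [MS1], as used by Bounemoura [Bo]. A "clock" orbit spends almost all its time near hyperbolic fixed points. A perturbation can therefore be switched on at a single moment of a very long orbit at little cost. An approximate analytic version of this idea (Lemma 6) lets us prescribe the return map of a drifting ball up to a small error.

A small error is not enough, because KAM tori do not confine orbits in dimension four. We remove the error exactly on a 3-sphere, using a KAM scheme whose counterterms are functions of one variable. The geometry is arranged so that their singularities stay outside a fixed strip.

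The scheme follows Moser's ideas of modifying terms and reversibility. Section 3 uses Mañé's Lagrangians and Bessi's constrained minimization [Be]. Section 4 uses Shilnikov's boundary value problem, and rescaling in the spirit of Gonchenko, Shilnikov and Turaev. A related density theorem for locally integrable analytic Hamiltonians has been announced by Krikorian (see [FPSS]); we do not use it.

A holomorphic map is called *real* if it commutes with complex conjugation.

## 2. A KAM theorem for a sphere

### 2.1. The model

For $z=(X,Y)\in\mathbb C^2\times\mathbb C^2$ put
$$J_l=X_l^2+Y_l^2,\qquad \Theta_l=Y_l\partial_{X_l}-X_l\partial_{Y_l},\qquad R_0(X,Y)=(X,-Y).$$
Let $A_\phi$ be the time-one map of $\phi\cdot\Theta$. For a small absolute constant $\kappa>0$, set
$$z(\tau,\phi)=(1+\kappa\cos4\tau)\,A_\phi(\cos\tau,\sin\tau,0,0),$$
$$s=\frac{J_1-J_2}{J_1+J_2},\qquad r=J_1+J_2-(1+\kappa(2s^2-1))^2.$$
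At $z(\tau,\phi)$ we have $s=\cos2\tau$ and $r=0$.

Let $D=\{\cos2\tau:|\operatorname{Im}\tau|\le\frac12\}$, a filled ellipse, and let
$$\mathcal Z_\rho=\{z(\tau,\phi):\cos2\tau\in\rho D,\ \phi\in\mathbb T^2\},\qquad \mathcal Z=\mathcal Z_1.$$
The real points of $\mathcal Z$ form a 3-sphere $\mathbb S$.

For $i=0,1$ define
$$u^i(z)=a^i\cdot X,\qquad a^i=\tfrac1{20}(\cos\chi_i,-\sin\chi_i),\qquad \chi_0=\tfrac{\pi}{24},\quad\chi_1=\tfrac{11\pi}{24}.$$
By symmetry $u^0(\mathcal Z)=u^1(\mathcal Z)$. This set $\mathcal S$ is star-shaped and lies in $\{|u|<\frac1{10}\}$.

Cut $\partial D$ into its four closed quadrant arcs, regarded as disjoint. On each arc let $\tau_\zeta$ be the continuous solution of $\cos2\tau=\zeta$ with $0\le\operatorname{Re}\tau\le\pi/2$, and put $z_\zeta=z(\tau_\zeta,0)$. Assign the index $i=0$ to the two right arcs and $i=1$ to the two left arcs. Near $z_\zeta$ we use $(s,\phi)$ as coordinates on $\mathcal Z$.

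**Lemma 1.** For small $\kappa>0$, the following hold for every $\zeta$ and its index $i$.

(a) The number $u^i(z_\zeta)$ is not real.

(b) Near $z_\zeta$,
$$u^i-u^i(z_\zeta)=c'\,(s-\zeta+Q(\phi))+O\big((|s-\zeta|+|\phi|^2)^2\big).$$
Here $c'\ne0$, and the quadratic form $Q(\phi)$ points strictly into $D$ at $\zeta$ for every real $\phi\neq0$.

(c) The point $z_\zeta$ is the only point of $\mathcal Z$ where $u^i$ takes the value $u^i(z_\zeta)$.

By convexity of $D$, (b) gives, on $\mathcal Z$ near $z_\zeta$,
$$|u^i-u^i(z_\zeta)|\ge c\,(|s-\zeta|+|\phi|^2).\tag{1}$$

*Proof.* By conjugation we may assume $\operatorname{Im}\tau_\zeta=\frac12$. Write $\chi=\chi_i$ and $w=\tau_\zeta+\chi$. The number $\vartheta=2\operatorname{Re}w$ lies in $[\frac\pi{12},\frac{7\pi}{12}]$ if $i=0$, and in $[\frac{17\pi}{12},\frac{23\pi}{12}]$ if $i=1$.

First let $\kappa=0$. Then
$$20u^i=\cos\chi\cos\tau\cos\phi_1-\sin\chi\sin\tau\cos\phi_2 .$$
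Its value at $z_\zeta$ is $\cos w\notin\mathbb R$. In the variable $\tau$, the form in (b) is
$$\frac{\phi_1^2}{2(\tan\tau+\tan\chi)}-\frac{\phi_2^2}{2(\cot\tau+\cot\chi)}.$$
Its imaginary part has the sign opposite to $\operatorname{Im}\tau$. This proves (a) and (b), which persist for small $\kappa$.

Still with $\kappa=0$, the value $20u^i$ is a convex combination of the four distinct numbers $\pm\cos(\tau\pm\chi)$ when $\tau$ is not real. These lie in a strictly convex ellipse with $\cos w$ on its boundary. Hence the value $u^i(z_\zeta)$ is taken only at $z_\zeta$ and at $z(-\tau_\zeta-2\chi,0)$.

For small $\kappa$, the second solution on $\{\phi=0\}$ moves to $\tau^*=-\tau_\zeta-2\chi+\kappa\tau_1+O(\kappa^2)$, where
$$\tau_1=2\sin4\chi\,\cot w\,\sin4w=2\sin4\chi\,(1+2\cos2w+\cos4w).$$
Thus
$$\operatorname{Im}\tau_1=-4\sinh1\,\sin4\chi\,\sin\vartheta\,(1+2\cosh1\cos\vartheta)<0,$$
because $\sin4\chi\sin\vartheta>0$ and $\cos\vartheta>-0.26$. So $\operatorname{Im}\tau^*<-\frac12$.

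The analogue of (1) centred at $(\tau^*,0)$ holds for $|\operatorname{Im}\tau|\le|\operatorname{Im}\tau^*|$, on a neighbourhood of uniform size. It excludes solutions in $\mathcal Z$ near this point. Estimate (1) and compactness exclude all other solutions. ∎

Let $\mathcal C$ be the compact set of the values $u^i(z_\zeta)$, and let $\widehat{\mathbb R}=\mathbb R\cup\{\infty\}$. Then
$$\mathcal C\cap(\widehat{\mathbb R}\cup\varrho\mathcal S)=\emptyset\qquad(0\le\varrho<1).\tag{2}$$
Indeed $\varrho u^i(z(\tau,\phi))=u^i(z(\tau,\phi'))$ with $\cos\phi'_l=\varrho\cos\phi_l$, and this last point has $Y\neq0$.

### 2.2. Statement

Fix the following data.

- A vector $\alpha\in\mathbb R^2$ with $|\sin(k\cdot\alpha)|\ge c_\alpha|k|^{-3}$ for all $k\in\mathbb Z^2\setminus\{0\}$, where $c_\alpha>0$.
- A Poisson bracket $\{X_l,Y_l\}=\hbar_l\in\mathbb R$, with $|\hbar_1|\ge|\hbar_2|>0$.
- Real linear canonical coordinates $(q^i,y^i)$ for $i=0,1$. We require that $q_1^i=u^i$, that $y^i_2$ depends only on $X$, and that $q_2^i,y_1^i$ depend only on $Y$. Thus
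$$q_2^i=\gamma_i(\hbar_2a_2^iY_1-\hbar_1a_1^iY_2),\tag{3}$$
and any real $\gamma_i\ne0$ can occur.
- A conjugation-invariant open neighbourhood $\mathcal U$ of $\widehat{\mathbb R}$ in the Riemann sphere, with $\overline{\mathcal U}\cap\mathcal C=\emptyset$.

A *counterterm* is a triple $\mathbf c=(V^0,V^1,P)$. Each $V^i=(V^i_0,V^i_1)$ is a pair of bounded holomorphic functions on $\mathcal U$, and $P$ is a polynomial of degree at most $m$ in two variables. Counterterms form a Banach space. Write $jV=(V_0,V_1,V_0',V_1')$.

For $v=(v_0,v_1,v_0',v_1')\in\mathbb C^4$ define, in the coordinates $(q^i,y^i)$ and $(q^0,y^0)$ respectively,
$$k^i_v(q,y)=(q_1,\ q_2+v_1,\ y_1-v_0'-y_2v_1',\ y_2),\qquad k_P(q,y)=(q,y-\nabla P(q)).$$
Put $K^0_*(z,v,\mathbf c)=A_\alpha k_Pk^0_v(z)$ and $K^1_*(z,v,\mathbf c)=k^1_{-v}(z)$.

**Proposition 2.** There is an absolute integer $m\ge4$ such that the following holds. Fix the data above and a neighbourhood of $\mathcal Z\times\{0\}\times\{0\}$. Let $K^0,K^1$ be real holomorphic maps on this neighbourhood, sufficiently close to $K^0_*,K^1_*$ in the supremum norm. Suppose that
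$$\partial_{v_1'}K^i=\mathsf y^i\,\partial_{v_0'}K^i\quad\text{for scalar functions }\mathsf y^i.\tag{4}$$
Put $F^i_{\mathbf c}(z)=K^i(z,jV^i(u^i(z)),\mathbf c)$. Then there are a real counterterm $\mathbf c$ and $C^1$ embeddings $H^i:\mathbb S\to\mathbb R^4$, commuting with $R_0$, such that
$$F^0_{\mathbf c}\circ H^0=F^1_{\mathbf c}\circ H^1\circ A_\alpha .$$
As $K^i\to K^i_*$, the counterterm tends to $0$ and the embeddings tend to the inclusion in $C^1$.

### 2.3. Correcting the frequencies

For a holomorphic vector field $E$, let $\langle E\rangle$ be the average of $A_\phi^*E$ over $\mathbb T^2$. On $\{Y=0\}$, its $Y_l$-component is odd in $X_l$ and even in the other variable. It therefore equals $-X_l(\mathcal ME)_l(J)$ for a holomorphic function $\mathcal ME$. By torus invariance,
$$\langle E-R_0^*E\rangle=2\,\mathcal ME\cdot\Theta.\tag{5}$$
On $\{r=0\}$ we regard $\mathcal ME$ as a function of $s$. By the maximum principle, the division by $X_l$ costs only a constant in estimates.

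Consider operators from counterterms to vector fields along $\mathcal Z_\rho$ of the form
$$\begin{aligned}\mathcal L\mathbf c&=\mathcal R\mathbf c+\mathcal L^0V^0+A_\alpha^*\mathcal L^1V^1,\\ \mathcal L^iV&=V_0(f^i)\,b^i_0+V_1(f^i)\,b^i_1+\big(V_0'(f^i)+\mathsf y^iV_1'(f^i)\big)\,b^i .\end{aligned}\tag{6}$$
The coefficients are real and holomorphic near $\mathcal Z_\rho$, and $f^i\circ R_0=f^i$. The real operator $\mathcal R$ is bounded on the space of counterterms. The other two terms are defined wherever $V^i$ extends holomorphically to the values of $f^i$.

The *model* operator has
$$\rho=1,\quad f^i=u^i,\quad \mathsf y^i=y^i_2,\quad b^i_0=0,\quad b^i_1=\partial_{q_2^i},\quad b^i=-\partial_{y_1^i},\quad\mathcal R\mathbf c=-\nabla P\cdot\partial_{y^0}.$$
Let $\mathcal A(\rho D)$ be the space of continuous maps $\rho D\to\mathbb C^2$ that are holomorphic inside.

**Lemma 3.** There is an absolute $m\geq4$ with the following property. Suppose that $\rho$ is close to $1$, and that the coefficients and $\mathcal R$ are close to the model on $\mathcal Z_\rho$, together with their derivatives up to order five. Then for each $g\in\mathcal A(\rho D)$ there is a counterterm with $\mathcal M\mathcal L\mathbf c=g$ inside $\rho D$.

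The functions $V^i$ are holomorphic off compact sets $\mathcal C^i$ lying near $\mathcal C$, and
$$\|\mathbf c\|\le C\|g\|,\qquad |V^i|\le C\|g\|\big(1+\operatorname{dist}(\cdot,\mathcal C^i)^{-2}\big),\qquad \operatorname{dist}(f^i(\mathcal Z_{\rho-d}),\mathcal C^i)\ge cd$$
for small $d>0$. The constants are uniform. If $g$ is real, so is $\mathbf c$.

*Proof.* **Step 1: kernels.** Fix $\zeta$ and drop its index $i$. Let $f_\zeta$ and $\mathsf y_\zeta$ be the values of $f$ and $\mathsf y$ at $(s,\phi)=(\rho\zeta,0)$. Let $\mathcal C^i$ be the set of the values $f_\zeta$ with index $i$.

Put $h=s-\rho\zeta$ and $\ell=|h|+|\phi|^2$. Since $f\circ R_0=f$, the function $f$ is exactly even in $\phi$. Therefore Lemma 1(b) persists: near $(\rho\zeta,0)$,
$$f-f_\zeta=c'(h+Q(\phi))+O(\ell^2),\qquad |f-f_\zeta|\ge c\ell.$$
By Lemma 1(c), $|f-f_\zeta|$ is bounded below on the rest of $\mathcal Z_\rho$. This proves the distance estimate.

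Consider two counterterms whose only nonzero component is $V^i$:
$$G_1=\big((u-f_\zeta)^{-1},0\big),\qquad G_2=(u-f_\zeta)^{-2}\,(-\mathsf y_\zeta,1).$$
For each of them and for $s$ near $\rho\zeta$, formula (6) gives
$$\mathcal M\mathcal LG_l=\int_{\mathbb T^2}\frac{N(s,\phi)}{(f-f_\zeta)^3}\,d\phi,\qquad N(\rho\zeta,0)=0.$$
We may replace $N$ by its even part in $\phi$. Then $N=n_0h+n_2(\phi)+O(\ell^2)$ with $n_2$ quadratic. Since $\int\ell^{-1}d\phi=O(1+|\log|h||)$,
$$\mathcal M\mathcal LG_l=\int_{\mathbb R^2}\frac{n_0h+n_2(\phi)}{c'^3(h+Q(\phi))^3}\,d\phi+O(1+|\log|h||).$$
The last integral is holomorphic in $h$ on the inward half-plane, and homogeneous of degree $-1$. So it equals $\mathbf r_l/h$, where $\mathbf r_l\in\mathbb C^2$ depends continuously on the coefficients.

We claim that $\mathbf r_1,\mathbf r_2$ are independent. It suffices to check the model. There $b$ and $b_1$ form a basis of the $Y$-plane. Their images $\tilde b,\tilde b_1$ under $Y\mapsto(-Y_l/X_l(z_\zeta))_l$ form a basis of $\mathbb C^2$. Since $\mathsf y$ is even in $\phi$ in the model,
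$$\mathbf r_1=-\varkappa\tilde b,\qquad \mathbf r_2\in\varkappa\tilde b_1+\mathbb C\tilde b,\qquad \varkappa=\frac1{8\pi^2c'^2}\int_0^{2\pi}\frac{d\vartheta}{Q(\cos\vartheta,\sin\vartheta)}.$$
The values of $1/Q$ lie in an open half-plane, so $\varkappa\ne0$. This proves the claim.

We obtain a linear map $G_\zeta:\mathbb C^2\to\operatorname{span}(G_1,G_2)$ with
$$\mathcal M\mathcal LG_\zeta(s)=\frac{\mathrm{Id}}{\rho\zeta-s}+\mathcal K(\zeta,s),\qquad|\mathcal K(\zeta,s)|\le C(1+|\log|s-\rho\zeta||).$$

**Step 2: a Fredholm equation.** Put
$$\mathcal Gg=\frac\rho{2\pi\mathrm i}\oint_{\partial D}G_\zeta\, g(\rho\zeta)\,d\zeta.$$
Cauchy's formula gives $\mathcal M\mathcal L\mathcal G=\mathrm{Id}+\mathcal K$. The kernel of $\mathcal K$ is continuous off the diagonal and logarithmically bounded, so $\mathcal K$ is compact on $\mathcal A(\rho D)$.

Identify $\rho D$ with $D$ by scaling. As the coefficients tend to the model, the kernels converge uniformly away from the diagonal. By the logarithmic bound, $\mathcal K$ tends in norm to the model operator $\mathcal K_*$.

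**Step 3: the cokernel.** In the model, $\mathcal L\mathbf c$ is a Hamiltonian vector field, and
$$\mathcal M\mathcal L\mathbf c=2\operatorname{diag}(\hbar)\,\nabla_J\Big\langle P(q^0)+\sum_i\big(V_0^i(u^i)+y_2^iV_1^i(u^i)\big)\Big\rangle .$$
Write $q_1^0=a\cdot X$ and $q_2^0=\tilde a\cdot Y$. Then
$$\langle(q^0_1+\mu q^0_2)^{2k}\rangle=\sum_{j=0}^kc_{jk}\,[(a_1^2+\mu^2\tilde a_1^2)J_1]^j\,[(a_2^2+\mu^2\tilde a_2^2)J_2]^{k-j},\qquad c_{jk}>0.$$
By (3) and $|\hbar_1|a_1^2>|\hbar_2|a_2^2$, the ratio $(a_1^2+\mu^2\tilde a_1^2)/(a_2^2+\mu^2\tilde a_2^2)$ is not constant. By the Vandermonde determinant, the averages $\langle P\rangle$ give all polynomials in $J$ of degree at most $m/2$.

Gradients of polynomials in $J$, restricted to $\{r=0\}$, are dense in $\mathcal A(D)$. Indeed, $J_1-J_2$ is a univalent coordinate on this curve near $D$, since $\kappa$ is small. Any pair of functions holomorphic near $D$ is the gradient, along the curve, of some function
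$$N_0(J_1-J_2)+(J_1+J_2)N_1(J_1-J_2).$$
Runge's theorem approximates $N_0$ and $N_1$ by polynomials.

The range of $\mathrm{Id}+\mathcal K_*$ is closed and has finite codimension. So for some $m$ the map $(g,P)\mapsto\mathcal M\mathcal L(\mathcal Gg+P)$ is onto in the model.

This $m$ is absolute. The span of the Hamiltonians corresponding to $G_1,G_2$ does not depend on the choice of $y_2^i$, so $\mathcal K_*$ depends on the data only through conjugation by $\operatorname{diag}(\hbar)$.

Surjectivity, with uniform bounds, persists under small perturbations in norm. The estimates follow from the form of $G_\zeta$. For real $g$, take the real part of $\mathbf c$; the sets $\mathcal C^i$ are conjugation-invariant. ∎

### 2.4. Proof of Proposition 2

Let $d_{j+1}=d_j^{3/2}$, $\rho_0=1$ and $\rho_{j+1}=\rho_j-d_j$. For $1\le a\le6$, let $\mathcal D_j(a)$ be the domain
$$s\in\operatorname{int}(\rho_j+ad_j)D,\qquad|r|<ad_j^9,\qquad\big||X_l+\mathrm iY_l|-|X_l-\mathrm iY_l|\big|<ad_j\quad(l=1,2).$$
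It is invariant under $\mathbb T^2$ and $R_0$, and lies within $Cd_j$ of $\mathcal Z_{\rho_j}$. The domain $\mathcal D_j(a+1)$ contains the $cd_j^9$-neighbourhood of $\mathcal D_j(a)$. It also contains $A_\phi\mathcal D_j(a)$ for $|\operatorname{Im}\phi|\le cd_j$.

We construct real $\mathbf c_j,H^i_j,\omega_j(J)$, starting from $0,\mathrm{id},\alpha$. Put $N_j(z)=A_{\omega_j(J(z))}z$. The induction hypotheses are:

1. $H^i_j$ and $\omega_j$ are holomorphic on $\mathcal D_j(3)$. The maps $H_j^i$ commute with $R_0$, and $\omega_j=\alpha$ on $\{r=0\}$.
2. $V^i_j$ is also holomorphic on the $d_j$-neighbourhood of $u^iH^i_j(\mathcal D_j(3))$.
3. The increments from step $j-1$ are at most $d_j^2$. This holds for $\mathbf c$ in norm, and on the above sets with derivatives up to order seven.
4. The error $e_j=F^0_{\mathbf c_j}H_j^0-F^1_{\mathbf c_j}H^1_jN_j$ is at most $d_j^L$ on $\mathcal D_j(2)$.

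We choose $L$ large, then $d_0$ small, then $K^i$ so close to $K_*^i$ that hypothesis 4 holds for $j=0$. The exponents $C$ below do not depend on $L$ or $j$. We drop the index $j$ from the maps.

**The linearized equation.** We seek new data $\mathbf c+\dot{\mathbf c}$, $H^i\circ(\mathrm{id}+\Delta^i)$ and $\omega+\dot\omega$, with $R_0^*\Delta^i=\Delta^i$. Let $G=D(F^1_{\mathbf c}H^1N)$. Up to quadratic terms, the new error is
$$G\,\big(E+\Delta^0-N^*\Delta^1-\dot\omega\cdot\Theta\big),\tag{7}$$
where
$$E=G^{-1}e+\mathcal L\dot{\mathbf c},\qquad \mathcal L\dot{\mathbf c}=G^{-1}\big(\partial_{\mathbf c}F^0[\dot{\mathbf c}]\circ H^0-\partial_{\mathbf c}F^1[\dot{\mathbf c}]\circ H^1N\big).$$

On $\mathcal Z_{\rho_j}$ we have $N=A_\alpha$. By (4), $\mathcal L$ has the form (6) there, with $f^i=u^i\circ H^i$. It is close to the model by hypothesis 3. Lemma 3 gives $\dot{\mathbf c}$ such that $\mathcal ME=0$ on $\{r=0\}$.

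Since $d_{j+1}\ll d_j$, the set $f^i(\mathcal D_{j+1}(6))$ stays at distance at least $cd_j$ from the singularities of $\dot V^i$. So $E$ is holomorphic and $O(d_j^{L-C})$ on $\mathcal D_{j+1}(6)$. Put $\dot\omega=\mathcal ME$.

Next we solve
$$\big(N^*-(N^{-1})^*\big)\Delta^1=E-R_0^*E-2\dot\omega\cdot\Theta.\tag{8}$$
By (5), the right side has zero average. On the Fourier mode $A_\phi^*\Delta=e^{\mathrm ik\cdot\phi}\Delta$, the operator on the left is
$$2\mathrm i\sin(k\cdot\omega)-2\cos(k\cdot\omega)\,\mathcal N,\qquad\text{where }\mathcal N\Delta=d\omega(\Delta)\cdot\Theta\text{ and }\mathcal N^2=0.$$
On $\mathcal D_{j+1}(6)$ we have $|\omega-\alpha|\le Cd_{j+1}^9$. So for $0<|k|\le d_{j+1}^{-2}$ this operator has an inverse of norm $O(|k|^6)$.

Solve (8) for these modes. The discarded modes sum to $O(e^{-c/d_{j+1}})$ on $\mathcal D_{j+1}(4)$. The operator anticommutes with $R_0^*$, and the right side is $R_0$-anti-invariant. Hence $\Delta^1$ is $R_0$-invariant.

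Let $\Delta^0$ be the $R_0$-invariant part of $N^*\Delta^1-E$. Then (7) vanishes up to the discarded modes.

**Convergence.** All corrections are $O(d_j^{L-C})$. All margins, including the distance to the new singularities, are at least $d_j^C$. Cauchy's estimates give hypotheses 1–3 at step $j+1$. They also bound the quadratic terms, including $De\cdot\Delta^0$, by $d_j^{2L-C}$. For large $L$ this is much smaller than $d_{j+1}^L$, which gives hypothesis 4.

The counterterms converge in norm, and the maps $H^i_j$ converge in $C^1$ on $\mathbb S$. On $\mathbb S$ we have $N_j=A_\alpha$, and $u^iH^i_j$ is real, so its values lie in $\mathcal U$. We can therefore pass to the limit in hypothesis 4. ∎

## 3. A drifting heteroclinic orbit

From now on $m$ is the integer of Proposition 2. On $\mathbb A^2$ write $\theta=(x,t)$ and $u=\tan(x/2)$. The angle $t$ is the clock. Put
$$\iota(x,t)=(x,-t),\qquad R(x,t,I_1,I_2)=(x,-t,-I_1,I_2),\qquad\mathbf e=(0,0,2\pi,0).$$

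We use generating functions $L(\theta,\theta')=\frac12|\theta'-\theta|^2+\Pi(\theta,\theta')$, with $I=-\partial_\theta L$ and $I'=\partial_{\theta'}L$. Here $\Pi$ is real-analytic on $\mathbb T^4$ and small on the complex strip of width $2$.

The resulting map is exact symplectic, close to $\Phi$, and commutes with the action translations by $2\pi\mathbb Z^2$. It is reversed by $R$ if $L$ is *symmetric*, meaning $L(\theta,\theta')=L(\iota\theta',\iota\theta)$.

For $\beta,\nu>0$, let $f$ be the time-one map of $\dot t=\beta\cos t\,(\cos^2t+\nu)$. Define
$$b(t,t')=\tfrac12(1+\tfrac1m)\beta\nu(\sin t+\sin t'),\qquad\varphi(u,t)=(e^{-b(t,f(t))}u,\ f(t)).$$
The torus map $\varphi$ has a sink at $(0,\pi/2)$ and a source at $(0,-\pi/2)$. Its derivative at the sink is
$$\Lambda=\operatorname{diag}(\lambda^{1+1/m},\lambda),\qquad\lambda=e^{-\beta\nu}.$$
This contraction is nonresonant, so Poincaré's linearization theorem applies. Put $O_\pm=(0,\pm\pi/2,0,0)$.

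**Proposition 4.** There are small $\beta,\nu>0$ and a symmetric $L$, with $\Pi$ arbitrarily small, whose map $\Psi_0$ has the following properties.

(a) The torus $Z=\{I=0\}$ is invariant, with dynamics $\varphi$.

(b) There is a transverse heteroclinic orbit $(p_k)$ from $O_+$ to $O_-+\mathbf e$, and $t(p_k)\notin\pi\mathbb Z$ for all $k$.

(c) At $p_0$, take the coordinate vectors of the diagonal linearizing coordinates on $W^u(O_+)$ and on $W^s(O_-+\mathbf e)$. All four symplectic pairings between the two pairs are nonzero.

*Proof.* **Step 1: the generating function.** For an increasing homeomorphism $g$ of $\mathbb R$, put
$$\ell_g(t,t')=\int_{g(t)}^{t'}(g^{-1}(\xi)-t)\,d\xi.$$
This function is nonnegative and vanishes exactly on the graph of $g$. Its partial derivatives are $g(t)-t'$ and $g^{-1}(t')-t$.

Let $\psi_b$ be the time-$b$ map of $\dot x=-\sin x$, which sends $u$ to $e^{-b}u$. Set
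$$L=\ell_{\psi_{b(t,t')}}(x,x')+\ell_f(t,t')+\mu\, d(t,t')\,(G(\theta)+G(\theta')),$$
$$d(t,t')=2-\cos(t'-f(t))-\cos(t-f^{-1}(t')).$$
Here $G\ge0$ is a trigonometric polynomial, even in $t$.

The functions $f-\mathrm{id}$ and $\psi_b-\mathrm{id}$ have zero mean, and $f(-t)=-f^{-1}(t)$. Hence $L$ has the required form and is symmetric. It vanishes to second order on the graph of $\varphi$, which gives (a).

Let $\hat f=\max(f,f^{-1})$. Comparing partial derivatives shows that $\ell_{\hat f}-\ell_f=S(t)-S(t')$, where $S'=\hat f-f$. So replacing $\ell_f$ by $\ell_{\hat f}$ gives a function $\hat L\ge0$ with the same orbits.

We choose the parameters in the order $\beta,r,G,\mu,n_*,N,\nu$, taking $\nu=0$ until the last choice.

Take $r>0$ so small that $\hat f^{\pm1}$ moves the points near $\pi$ by more than $5r$. Put
$$Q=[-1,1]\times[\pi-r,\pi+r],\qquad d^+(t)=d(t,\hat f(t)),\qquad d^-(t)=d(\hat f^{-1}(t),t).$$
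The functions $d^\pm$ are positive near $\pi$.

Along an $\hat f$-orbit we have $d\le C|t'-t|$. So the sum of $d$ along such an orbit is at most a constant $C_0$, uniformly for small $\nu$. By the Weierstrass theorem, choose $G$ so that:

- $(d^++d^-)G\le1$ at $(0,\pi)$;
- $(d^++d^-)G\ge7$ on $\partial Q$;
- $G\le1/(12C_0+32)$ where $\operatorname{dist}(t,\pi+2\pi\mathbb Z)\ge2r$.

**Step 2: minimization.** Take $\mu>0$ small, an integer $n_*\ge2\pi/\mu$, and a large multiple $N$ of $n_*$. Let $k_1=0$, $k_2=2N$, and $k_{j+1}=k_j+N$ for $2\le j<n_*$. Put $k_0=-\infty$ and $k_{n_*+1}=\infty$.

Let $\bar x_k$ have slope $v_j=2\pi j/n_*$ on $[k_j,k_{j+1}]$, with $\bar x_0=0$. Then each $\bar x_{k_j}$ lies in $2\pi\mathbb Z$. We minimize
$$\sum_{j=0}^{n_*}\ \sum_{k_j\le k<k_{j+1}}\Big[\hat L(\theta_k,\theta_{k+1})-v_j(x_{k+1}-x_k)+\tfrac12v_j^2\Big]-\frac{2\pi}{n_*}\sum_{j=1}^{n_*}(x_{k_j}-\bar x_{k_j})$$
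under the constraints
$$z_j:=\theta_{k_j}-(\bar x_{k_j},2\pi j)\in Q,\qquad t_k\ge\tfrac{5\pi}2\ \ (k<0),\qquad t_k\le2\pi n_*+\tfrac{3\pi}2\ \ (k>k_{n_*}).$$
The terms in both infinite tails are nonnegative. A minimizer exists by coercivity and lower semicontinuity.

For given endpoints, the minimum of the $j$-th inner sum is
$$\mu\big[(d^+G)(z_j)+(d^-G)(z_{j+1})+\mathrm{err}\big],\qquad|\mathrm{err}|\le1,\tag{9}$$
where the term at an infinite endpoint is omitted. We check both bounds.

For the upper bound on a finite segment, let $x_k$ be linear; this costs at most $2/N$. Let $t_k$ follow three $\hat f$-orbits, with two jumps near the intervening fixed points. The cost of the jumps in $\ell_{\hat f}$ tends to $0$ as $N\to\infty$. The remaining $G$-terms contribute at most $\mu/2$.

For the lower bound, a minimizing segment has $\sum\ell_{\hat f}=O(\mu)$. Therefore
$$t_{k+1}=\hat f(t_k)+O(\sqrt\mu).\tag{10}$$
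Now discard all nonnegative terms except the two endpoint terms.

On the finitely many finite segments, these estimates persist for small $\nu>0$. On the tails they hold directly for all small $\nu>0$, using test paths along which both $\ell$-terms vanish. Fix such a $\nu$.

By (9), moving some $z_j$ from $\partial Q$ to $(0,\pi)$ lowers the action by at least $\mu(7-1-4-1)>0$. So the constraints on the $z_j$ are inactive.

The tail constraints are inactive too. Both $\partial_tL$ and $\partial_{t'}L$ vanish when $t=t'=\pm\pi/2$, and $\partial_t\partial_{t'}L<0$. If $k<0$ were the largest index with $t_k=5\pi/2$, increasing $t_k$ would lower the action. The other tail is treated in the same way. So the minimizer is an orbit.

On the left tail both $\ell$-terms tend to zero, and (10) gives $t_k\in[5\pi/2,3\pi]$. Hence $t_k\to5\pi/2$. The sequence $x_k$ is then an asymptotic pseudo-orbit of a north–south circle map, so it converges to $0$ or $\pi$ modulo $2\pi$. The right tail is similar.

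Put $\Sigma_\pm=(\pi,\pm\pi/2,0,0)$. We have found an orbit from $O_+$ or $\Sigma_+$ to $O_-+\mathbf e$ or $\Sigma_-+\mathbf e$. All these fixed points are hyperbolic.

By (10), the clock crosses each level $\pi+2\pi j$ exactly once, within one step of $k_j$. The first gap between crossings is about $2N$ and the last is about $N$. So the projection of this orbit to $\mathbb T^4$ is not $R$-invariant.

There is also an orbit from $O_+$ to $\Sigma_+$ outside $Z$. It is given by $t_k=\pi/2$ and $x_{k+1}=\psi_b^{-1}(x_k)$, with $b=b(\pi/2,\pi/2)$. Its mirror image under $R$ goes from $\Sigma_-$ to $O_-$.

**Step 3: general position.** Let $\mathsf d$ be the symmetrization of $\sum_l\big(1-\cos(\theta'-\varphi(\theta))_l\big)$. It vanishes exactly on the graph of $\varphi$. We perturb $L$ by $\mathsf d$ times symmetric trigonometric polynomials. This preserves (a). In every $C^k$ topology, these perturbations approximate all symmetric smooth bumps supported off that graph.

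Compact pieces of the invariant manifolds, and their nonresonant linearizing parametrizations, depend differentiably on the map in a sufficiently high $C^k$ topology [CFL]. So if finitely many quantities built from their jets can be varied independently by bumps, they can also be varied independently by our analytic perturbations.

Consider a heteroclinic orbit outside $Z$ that is not $R$-invariant on $\mathbb T^4$. A small bump at one of its points, together with the mirror bump, meets the orbit only there. Such bumps vary arbitrarily the position and the Lagrangian tangent plane of the local unstable manifold at the next point, while leaving the local stable manifold unchanged.

By the submersion theorem, an arbitrarily small analytic perturbation therefore has transverse heteroclinic orbits near both orbits of Step 2. By reversibility, the mirror connection is transverse as well. The inclination lemma joins these connections into a transverse heteroclinic orbit from $O_+$ to $O_-+\mathbf e$. It has the same pattern of clock crossings, so it is not $R$-invariant.

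Bumps realize any finitely supported variation of this orbit. They also vary the derivative of the map at one of its points through all nearby symplectic matrices. Hence each $t(p_k)$, and each pairing in (c), has nonzero differential with respect to the perturbation. Only finitely many $t(p_k)$ are near $\pi\mathbb Z$. A last small perturbation gives (b) and (c). ∎

## 4. Long passages and synchronization

Fix $\Psi_0$. Constants may now depend on it. For a large integer $T$ put
$$\delta=\lambda^{T/m},\qquad w=\delta^{2m+2},\qquad n(t)=\tfrac14(3+\cos t).$$
Let $\Omega_i=\{|u|<\frac12,\ |t-i\pi|<r_0\}\subset\mathbb C^2$ for $i=0,1$, with $r_0$ small. On $\Omega_i$ use the rescaled coordinates
$$q_1=n(t-i\pi)\,u,\qquad q_2=(t-i\pi)/\delta,\qquad I\cdot d\theta=w\,y\cdot dq.\tag{11}$$
In these coordinates $R$ becomes $(q_1,-q_2,-y_1,y_2)$.

**Lemma 5.** For large $T$ and $(\theta,\theta')\in\Omega_0\times\Omega_1$, there is an orbit segment of $\Psi_0$ of length $2T$ from $(\theta,I)$ to $(\theta',I')+\mathbf e$. It depends holomorphically on $(\theta,\theta')$ and is real for real data. Up to $O(\delta^2)$, it follows the forward $\varphi$-orbit of $\theta$, then $(p_k)$, then the translated backward $\varphi$-orbit of $\theta'$.

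Its generating function, defined by $dW=I'd\theta'-Id\theta$, satisfies
$$W=S(\theta)+S'(\theta')+w\,\big(q\cdot Mq'+o(1)\big)\tag{12}$$
uniformly for bounded $q_2,q_2'$. The functions $S,S'$ depend on $T$ and are $O(\delta^m)$ on $\Omega_0,\Omega_1$. The real matrix $M$ is independent of $T$, is invertible, and has no zero entry.

*Proof.* The sink of $\varphi$ is linearized by a map $\mathbf k(u,t)=(e(t)u,k(t))$. Here $k$ linearizes $f$, and
$$e(t)=\prod_{j\ge0}\lambda^{-1-1/m}e^{-b(f^jt,f^{j+1}t)}.$$
This map is holomorphic near both $\overline\Omega_0$ and $\overline\Omega_1$.

Take the cotangent lift of $\mathbf k$. Straighten the Lagrangian manifold $W^u(O_+)$, and linearize the dynamics on it by a second cotangent lift. This gives holomorphic symplectic coordinates near $O_+$ in which $\Psi_0$ has generating function $\eta'\cdot\Lambda\xi+O(|\xi|^2|\eta'|^2)$. Thus
$$\xi'=\Lambda\xi+O(|\xi|^2|\eta'|),\qquad\eta=\Lambda\eta'+O(|\xi||\eta'|^2).$$
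Prescribe small $\xi_0$ and $\eta_T$. The contraction principle, in the norm $\sup_k(\lambda^{-k}|\xi_k|+\lambda^{k-T}|\eta_k|)$, gives an orbit with
$$\xi_k=\Lambda^k\xi_0+O(T\lambda^{T+k}),\qquad\eta_k=\Lambda^{T-k}\eta_T+O(T\lambda^{2T-k}).$$

Transport the chart by a fixed number of iterates to $\overline\Omega_0\times\{0\}$ and to $p_0$, compensating by the corresponding powers of $\Lambda$. Call the latter chart $(\xi^+,\eta^+)$. Segments of length $T$ from $(\theta,I)$ to points near $p_0$ are then parametrized by $(\theta,\eta^+)$, and
$$\xi^+=\Lambda^T\mathbf k(\theta)+O(T\lambda^{2T}),\qquad I=D\mathbf k(\theta)^{\top}\Lambda^T\eta^++O(T\lambda^{2T}).$$
By reversibility, the second half of the segment satisfies $\xi^-=\Lambda^T\mathbf k(\iota\theta')+O(T\lambda^{2T})$. Here $\{\xi^-=0\}$ is the local stable manifold at $p_0$.

By transversality, $(\xi^+,\xi^-)$ are coordinates near $p_0$. The implicit function theorem joins the two halves.

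Let $M_0=-\partial\eta^+/\partial\xi^-$ at $p_0$. The entries of its inverse are, up to sign, the pairings in Proposition 4(c). So $M_0$ has no zero entry. Cauchy's estimates on slightly larger domains give
$$\partial_\theta\partial_{\theta'}W=-\partial_{\theta'}I=D\mathbf k(\theta)^{\top}\Lambda^TM_0\Lambda^TD(\mathbf k\circ\iota)(\theta')+O(T\lambda^{3T}).$$

Integrate from the centres of $\Omega_0$ and $\Omega_1$. We have $I,I'=O(\delta^m)$ and $T\lambda^{3T}=o(w)$. Moreover,
$$\Lambda^T(\mathbf k(\theta)-\mathbf k(0,0))=\sqrt w\,\big((e(0)q_1,\ k'(0)q_2)+o(1)\big),$$
and similarly at the other end. This gives (12), with $M$ equal to $M_0$ multiplied on both sides by invertible diagonal matrices. ∎

Let $E\subset\mathbb T$ be the smallest closed set that contains all $f^k(0)$ and $t(p_k)$ and is invariant under $t\mapsto-t$ and $t\mapsto t+\pi$. Its only accumulation points are $\pm\pi/2$.

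**Lemma 6 (synchronization).** Fix an integer $K\ge2$. For small $\delta$ there is a real trigonometric polynomial $g$ such that, for complex $t$:

- $|g|\le C\delta^{-1/2}$ when $|\operatorname{Im}t|\le1$;
- $|g-1|\le\delta^{K-1}$ when $|t|\le\delta^{1/2}$;
- $|g|\le\delta^{K-1}$ when $\operatorname{dist}(t,E\setminus\{0\})\le\delta^{1/2}$.

*Proof.* Only finitely many points of $E\setminus\{0\}$ satisfy $|\cos t|\ge\frac12e^{-2K^2}$. Fix an even trigonometric polynomial $g_0$ that vanishes to order $2K$ at these points and has $g_0(0)=1$.

Put $j=\lceil\log(1/\delta)/(2K)\rceil$ and $g_1=g_0\cos^jt$. On the three sets in the statement we have, respectively,
$$g_1=O(\delta^{-1/(2K)}),\qquad g_1=1+O(j\delta),\qquad g_1=O(\delta^K).$$
Take $g=1-(1-g_1)^K$. ∎

## 5. Proof of the theorem

### 5.1. Matching the linear model

We first choose $\alpha,\hbar_l,\gamma_i$ so that the matrix $\mathsf B_{jk}=\{q^0_j,\ q^1_k\circ A_\alpha\}$ equals $-M^{-\top}$.

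Write $C_l=\cos\alpha_l$, $S_l=\sin\alpha_l$, $\mathsf t=\tan\chi_0$ and $p=\frac1{400}\sin\chi_0\cos\chi_0$. From (3),
$$\begin{aligned}\mathsf B_{11}&=p(\hbar_1S_1+\hbar_2S_2),&\mathsf B_{12}&=-p\gamma_1\hbar_1\hbar_2(C_1/\mathsf t-\mathsf tC_2),\\ \mathsf B_{21}&=p\gamma_0\hbar_1\hbar_2(\mathsf tC_1-C_2/\mathsf t),&\mathsf B_{22}&=p\gamma_0\gamma_1\hbar_1\hbar_2(\hbar_2S_1+\hbar_1S_2).\end{aligned}$$
With $h=\hbar_1/\hbar_2$, this gives
$$\frac{\mathsf B_{11}\mathsf B_{22}}{\mathsf B_{12}\mathsf B_{21}}=-\frac{S_1^2+S_2^2+(h+1/h)S_1S_2}{(C_1/\mathsf t-\mathsf tC_2)(\mathsf tC_1-C_2/\mathsf t)}.$$

Choose a Diophantine $\alpha\in(0,\pi/2)^2$ close to a point where $C_1=\mathsf t^2C_2$, with nonzero denominator. The denominator is then as small as we like, while $S_1-S_2$ stays away from zero. As $h$ runs over $(-\infty,-1]$, the numerator covers $(-\infty,(S_1-S_2)^2]$. So we can match this ratio with that of $-M^{-\top}$.

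Scale $(\hbar_1,\hbar_2)$ to match $\mathsf B_{11}$. Then choose $\gamma_1$ and $\gamma_0$ to match $\mathsf B_{12}$ and $\mathsf B_{21}$. The last entry matches automatically.

Consequently $A_\alpha$, read from $(q^0,y^0)$ to $(q^1,y^1)$, has a generating function
$$\tfrac12q\cdot\mathsf Cq+q\cdot Mq'+\tfrac12q'\cdot\mathsf C'q'.\tag{13}$$
We identify the chart (11) over $\Omega_i$ with the model coordinates $(q^i,y^i)$. This identifies $R$ with $R_0$.

### 5.2. The strip

The maps $\mathfrak s_i(\theta)=n(t-i\pi)\tan(x/2)$ send $\mathbb T^2$ into $\widehat{\mathbb R}$. By (2), there is an absolute $\sigma>0$ such that they send $\{|\operatorname{Im}\theta|_\infty\le4\sigma\}$ into a compact subset $\mathcal U_0$ of the Riemann sphere that is disjoint from $\mathcal C$. We also require $\cosh4\sigma\le9/8$.

This is the constant $\sigma$ of the theorem. It does not depend on $\Psi_0$.

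Let $\varrho=\max(\frac12,e^{-b(0,f(0))})<1$. By (2), we can choose the set $\mathcal U$ of Section 2.2 to contain $\mathcal U_0\cup\varrho\mathcal S$.

### 5.3. Two synchronized kicks

Let $\mathbf c=(V^0,V^1,P)$ have norm at most $1$. Take $g$ from Lemma 6, with $K$ to be fixed in Section 5.4.

The first kick turns (12) into (13). The functions
$$S-w\big(\tfrac12q\cdot\mathsf Cq-P(q)\big),\qquad\big(S'-\tfrac w2\,q'\cdot\mathsf C'q'\big)\circ\iota$$
are $O(\delta^m)$ on $\Omega_0$ and $\Omega_1$ respectively. Expand them in powers of $\sin x$ and $\sin t$. The series converge for $|\sin x|\le\frac34$ and small $|\sin t|$.

Truncate at degree $m+2$ in $\sin t$ and at degree
$$N_\delta=\Big\lceil\frac{m\log(1/\delta)}{2\log(3/2)}\Big\rceil$$
in $\sin x$. Call the resulting trigonometric polynomials $U^0$ and $U^1$. Where $|\sin x|,|\sin t|\le\frac98$, they are $O(\delta^m(3/2)^{N_\delta})=O(\delta^2)$.

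For $|u|\le\frac1{10}$ we have $\frac43|\sin x|<0.27<(2/3)^3$. So for such $u$ and bounded $q_2$, the truncation error is
$$O(\delta^m\,0.27^{N_\delta}+\delta^{2m+3})=o(w).\tag{14}$$
Define $\mathsf k_U(\theta,I)=(\theta,I-\nabla U)$, where $U=g(t)U^0+g(t-\pi)U^1$.

The second kick carries the functions $V^i$. Put
$$\Gamma(\theta,I')=\sum_{i=0,1}g(t-i\pi)\Big[w\,V_0^i(\mathfrak s_i(\theta))+\delta\sin I_2'\;V_1^i(\mathfrak s_i(\theta))\Big].$$
Define $\mathsf k_V:(\theta,I)\mapsto(\theta',I')$ by $I'=I-\partial_\theta\Gamma$ and $\theta'=\theta+\partial_{I'}\Gamma$.

Finally set
$$\mathsf k=\mathsf k_U\circ\mathsf k_V,\qquad\Psi=(R\mathsf k^{-1}R)\circ\Psi_0\circ\mathsf k .$$
For real $\mathbf c$, this is an exact symplectic diffeomorphism. It is reversed by $R$ and commutes with the action translations.

On the strip of width $4\sigma$ we have $U=O(\delta^{3/2})$ and $\Gamma=O(\delta^{1/2})$. So assertion 1 of the theorem holds, uniformly in $\mathbf c$, once $\Pi$ is small and $T$ is large.

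### 5.4. The hypotheses of Proposition 2

The equation $\Psi^{2T}z=z'+\mathbf e$ is equivalent to $F^0(z)=F^1(z')$, where
$$F^0=(R\mathsf k_UR)^{-1}\,\Psi_0\,(\mathsf kR\mathsf k^{-1}R\Psi_0)^{2T-1}\,\mathsf k_U\,\mathsf k_V-\mathbf e,\qquad F^1=R\mathsf k_VR.$$
We read these maps in the charts (11).

In the rightmost factor of $F^0$, the pair $V^0$ enters only through $jV^0(q_1)$, evaluated at the initial point. Replace this jet, in that factor only, by an independent variable $v$. This defines $K^0(z,v,\mathbf c)$. Define $K^1$ from $F^1$ in the same way, replacing $jV^1(q_1)$.

We now show that $K^i\to K^i_*$ as $T\to\infty$, uniformly on a fixed small neighbourhood of $\mathcal Z\times\{0\}\times\{0\}$.

**The endpoint kicks.** In the chart over $\Omega_i$ we have $\mathfrak s_i=q_1$ and $\mathfrak s_{1-i}=q_1/2+o(1)$. The latter value lies in $\mathcal U$. So the term of $\Gamma$ with index $1-i$ is holomorphic in $\mathbf c$, and it is negligible by Lemma 6.

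By (11), $\delta\sin I_2/w=y_2+O(\delta)$. The equations defining $\mathsf k_V$ then show that it converges to $k^i_v$. Hence $K^1\to R_0k^1_vR_0=k^1_{-v}$.

The variables $v_0'$ and $v_1'$ enter those equations only through the combination
$$v_0'+\frac{\delta\sin I_2'}w\,v_1'.$$
Implicit differentiation gives (4) exactly. Composing with the remaining factors of $F^0$ preserves (4).

**The intermediate kicks.** Consider a segment from Lemma 5 with bounded $q_2,q_2'$ and with $q_1,q_1'$ near $\mathcal S$. At every time $0<k<2T$, its clock is within $O(\delta)$ of $E\setminus\{0,\pi\}$.

Moreover, either $x_k$ is within $O(\delta)$ of the real circle, or $u_k$ is within $O(\delta)$ of $\varrho_kq_1$ or $\varrho_kq_1'$, with $0<\varrho_k\le\varrho$. So both $\mathfrak s_i(\theta_k)$ lie in a fixed compact subset of $\mathcal U$. The same statements hold at the mirror points.

The intermediate kicks are therefore holomorphic in $\mathbf c$. By Lemma 6 they are within $O(\delta^{K-2})$ of the identity.

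Errors grow along the segment by at most $C^{2T}=\delta^{-K_1}$, where $K_1$ depends only on $\Psi_0$ and $m$. Fix $K>K_1+2m+5$. The total effect of the intermediate kicks is then $o(w)$, which is $o(1)$ in the charts.

**The main part.** The map $(R\mathsf k_UR)^{-1}\Psi_0^{2T}\mathsf k_U-\mathbf e$ has generating function $W-U(\theta)-U(\iota\theta')$. By (12) and (14), this function divided by $w$ converges to
$$\tfrac12q\cdot\mathsf Cq-P(q)+q\cdot Mq'+\tfrac12q'\cdot\mathsf C'q'.$$
This is the generating function of $A_\alpha k_P$.

The matrix $M$ is invertible, $A_\alpha\mathcal Z=\mathcal Z$, and $\mathcal S\subset\{|u|<\frac1{10}\}$. So the implicit function theorem gives convergence of the maps near $\mathcal Z$, for small $P$. Altogether, $K^0\to K^0_*$.

### 5.5. Conclusion

For large $T$, Proposition 2 provides a real counterterm and two $R$-invariant $C^1$ spheres $\mathbb S_0,\mathbb S_1\subset\mathbb A^2$, one in each chart, with
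$$\Psi^{2T}(\mathbb S_0)=\mathbb S_1+\mathbf e.$$
Applying $R$ gives $\Psi^{-2T}(\mathbb S_0)=\mathbb S_1-\mathbf e$. Since $\Psi$ commutes with translation by $\mathbf e$,
$$\Psi^{4T}(\mathbb S_0)=\mathbb S_0+2\mathbf e.$$

The sphere $\mathbb S_0$ bounds an open ball $B$ in its chart. This ball is the only relatively compact component of $\mathbb A^2\setminus\mathbb S_0$. Therefore $\Psi^{4T}(B)=B+2\mathbf e$, which is assertion 2. ∎
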